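\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\up{{\mathbf p}}
\def\mm{{\mathfrak m}}
\def\Homeo{{\rm Homeo}_+(S^1)}
\def\Mod{{\rm Mod}}
\def\Cyc{{\rm Cyc}}
\def\Or{{\rm Or}}
\def\sgn{{\rm sgn}}
\def\tp{{\rm type}}

\begin{document}

\title{The Norms of the Powers of the Euler Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $n$-th power of the Euler class of flat circle bundles has Gromov norm exactly $n!/(2n)!$. This gives the optimal Milnor--Wood inequality for circle bundles over manifolds of any even dimension, and equality is attained by smooth flat bundles. The same number is the norm of the $n$-th power of the bounded Euler class of every action on the circle with dense image. It is also the limit, for large genus, of the norm of the $n$-th power of the Euler class of the mapping class group with one marked point. The lower bounds come from a cochain map of norm one, constructed with an idempotent ultrafilter, from the bounded cochains of a free group to the complex of cyclic orders.
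\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gromov's norm on cohomology measures how large the characteristic numbers of a flat bundle can be in comparison with the simplicial volume $\|M\|$ of its base \cite{Gr}. For a real cohomology class of a discrete group, ordinary or bounded, this (semi)norm is the infimum of the sup norms of the representing cocycles. The basic example is the Euler class $e$ of the discrete group $\Homeo$, together with its bounded refinement $e_b$. The sharp inequality of Milnor and Wood \cite{Mi,Wo} is the statement $\|e\|=1/2$. Few norms are known exactly in higher degree; one of them is that of the Euler class of flat vector bundles \cite{BuM}.

Monod and Nariman \cite{MN} proved that the bounded cohomology of $\Homeo$ is the polynomial ring $\R[e_b]$, and that the same holds for the group of smooth diffeomorphisms. Thus the norm on the whole ring is described by the numbers $\|e_b^n\|$. Passing to an alternating cocycle gives the upper bound
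\[
c_n:=\frac{n!}{(2n)!}=\frac12,\ \frac1{12},\ \frac1{120},\ \dots
\]
This is the coefficient of the local formulas of Igusa \cite{Ig} and of Mn\"ev and Sharygin \cite{MS} for the powers of the Chern class. Bucher and Campagnolo \cite{BC} used the case $n=2$ to bound the signature of surface bundles. To our knowledge the exact norm was not known for any $n\geq 2$. We determine it for all $n$ (Theorems \ref{dense}, \ref{MW} and \ref{mcg}).

\begin{theorem} Let $n\geq 1$.

$(i)$ For every homomorphism $\rho:G\to\Homeo$ whose image is dense in the uniform topology, $\|\rho^*e_b^n\|=c_n$.

$(ii)$ Every oriented flat circle bundle over a closed oriented $2n$-manifold $M$ satisfies
\[
|\langle e^n,[M]\rangle|\leq c_n\,\|M\|,
\]
and there is a smooth flat circle bundle for which the two sides are equal and non-zero.

$(iii)$ Let $\Mod_{g,1}$ be the mapping class group of a closed surface of genus $g$ with one marked point. The norm of $e^n\in H^{2n}(\Mod_{g,1};\R)$ tends to $c_n$ as $g\to\infty$.
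\end{theorem}

The difficulty is the lower bound. The norm of a class can be computed with cochains on a homogeneous space when the stabilizers are amenable. Here the stabilizer of a point in $\Homeo$ contains free groups. In Thompson's group $T$ it is the group $F$, whose non-amenability has been announced in \cite{OA}. The spectral sequence of \cite{MN} only needs boundedly acyclic stabilizers, but it does not provide an isometry.

In Section \ref{sectJ} we construct a substitute for the missing invariant mean. It is a cochain map of norm one from the bounded cochains of a free group to the functions of cyclic orders (Proposition \ref{propJ}). We describe a finite cyclic order by its universal cover, an archimedean set in the sense of Connes and Consani \cite{CC}. We travel along this cover, subdividing each interval as we pass it, and record the journey as a word in the free group. The numbers of pieces are chosen along an idempotent ultrafilter, the tool of the Galvin--Glazer proof of Hindman's theorem \cite{HS}. Idempotence implies that a bounded function of the words cannot tell an omitted vertex from a subdivision point.

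In Section \ref{sectflat} we prove $(i)$ and $(ii)$. Using the results of \cite{GS,MN}, we also compute the $\ell^1$-seminorm on the homology of $T$, and hence the simplicial volume of every closed oriented manifold with fundamental group $T$. The non-vanishing of $e_b^n$ on $T$ follows from \cite{GS} and is recorded in \cite{BM}. It is used in the recent preprint \cite{JD} to produce classes with non-zero cup powers in the bounded cohomology of free groups. Statement $(i)$ applies to free groups as well and gives the exact norm of such powers.

In Section \ref{sectmcg} we prove $(iii)$. The class $e$ of $\Mod_{g,1}$ is, up to sign, the class $\psi$ of the moduli space of pointed curves. Morita \cite{Mor} showed that it is bounded, and Bowden \cite{Bo} that its norm is $1/2$. For the powers we combine Proposition \ref{propJ} with Harer's stability theorem \cite{Ha} and the bounded acyclicity of the stable mapping class group \cite{CFLM}. Appendix \ref{app} gives a short derivation of the known coefficient $c_n$.

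\section{The complex of cyclic orders and the free group}\label{sectJ}

\subsection{Generalities on cochains and cyclic orders}

All cochains are real. A $d$-cochain of a group $G$ is a function on $G^{d+1}$ invariant under left multiplication, and $C_b^d(G)$ is the space of bounded ones. The coboundary is $\delta=\sum(-1)^i\partial_i^*$, where $\partial_i$ omits the $i$-th entry. We refer to \cite{Fr} for the standard facts on bounded cohomology. We write $\N=\{0,1,\dots\}$, $\N_+=\N\setminus\{0\}$ and $S^1=\R/\Z$.

Let $\Cyc^d$ be the space of functions on the set of the $d!$ cyclic orders of $\{0,\dots,d\}$, with the sup norm. Equivalently, its elements are the $\Homeo$-invariant functions of $d+1$ distinct points of $S^1$. These spaces form a complex under $\delta$ (cf.\ \cite{Mn,MN}). The orientation cocycle $\Or(x_0,x_1,x_2)$ is $1$ on positively oriented triples, $-1$ on negatively oriented ones, and $0$ when two points coincide. Its cup power is
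\[
\Or^n(x_0,\dots,x_{2n})=\prod_{k=1}^n\Or(x_{2k-2},x_{2k-1},x_{2k}).
\]
A cyclic order $\sigma$ of $\{0,\dots,2n\}$ has a sign $\sgn(\sigma)$, namely the sign of the permutation obtained by cutting the circle. It does not depend on the cut, because a cycle of odd length is even. Define
\[
\Lambda:\Cyc^{2n}\to\R,\qquad \Lambda(\varphi)=\frac1{(2n)!}\sum_\sigma\sgn(\sigma)\varphi(\sigma).
\]
By Lemma \ref{lemapp},
\begin{equation}\label{Lambda}
|\Lambda(\varphi)|\leq\|\varphi\|,\qquad \Lambda\circ\delta=0,\qquad \Lambda\big((\Or/2)^n\big)=c_n.
\end{equation}

Let $\Phi$ be the free group on the letters $r_1,r_2,\dots$. We let $r_L$ act \emph{partially} on $\N$ by
\[
r_L\cdot i=i+1\quad(0\leq i<L-1),\qquad r_L\cdot(L-1)=0,
\]
and leave $r_L\cdot i$ undefined for $i\geq L$. A positive word $w$, possibly empty, acts by composition of these partial maps, the last letter acting first.

\begin{defn} A tuple $w=(w_0,\dots,w_d)$ of positive words is \emph{regular} if the integers $w_0\cdot0,\dots,w_d\cdot0$ are defined and distinct. The cyclic order of $\{0,\dots,d\}$ induced by the order of these integers is denoted by $\tp(w)$.
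\end{defn}

The goal of this section is the following statement.

\begin{prop}\label{propJ} There is a linear cochain map $J:C_b^\bullet(\Phi)\to\Cyc^\bullet$ such that $Jf(\sigma)$ lies between the infimum and the supremum of $f$ on the regular tuples of type $\sigma$.
\end{prop}

\subsection{The functional associated to an idempotent ultrafilter}

We fix an idempotent ultrafilter $\up$ on the semigroup $(\N_+,+)$. It exists by the Ellis--Numakura lemma \cite{HS}. It is non-principal, and every bounded function $h$ satisfies
\begin{equation}\label{idem}
\lim_{a\to\up}\ \lim_{b\to\up}h(a+b)=\lim_{c\to\up}h(c).
\end{equation}
Let $\mathcal S$ be the space of infinite sequences $x=(x_0,x_1,\dots)$ of positive integers, with the product topology. Let $\mathcal F$ be the space of bounded locally constant functions on $\mathcal S$. For $F\in\mathcal F$ and $a\in\N_+$, put $F_a(x)=F(a,x_0,x_1,\dots)$. Let $\mu_k:\mathcal S\to\mathcal S$ be the map which replaces the two entries $x_k,x_{k+1}$ by the single entry $x_k+x_{k+1}$. The next lemma uses the usual iteration of an ultrafilter along a well-founded tree.

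\begin{lem}\label{lemE} There is a linear functional $E:\mathcal F\to\R$ such that
\begin{equation}\label{rec}
\inf F\leq E(F)\leq\sup F,\qquad E(F)=\lim_{a\to\up}E(F_a).
\end{equation}
Moreover $E(F\circ\mu_k)=E(F)$ for all $k\geq0$.
\end{lem}

\begin{proof}
The finite sequences $t$ for which $F(t,\cdot)$ is not constant form a tree. It has no infinite branch, since $F$ is locally constant. We define $E(F)$ by induction on the ordinal rank of this tree. If $F$ is constant, $E(F)$ is its value. Otherwise $E(F)$ is given by the limit in \eqref{rec}. The limit formula then holds for constants too, and the bounds follow by induction. Linearity follows by induction on the well-founded tree of those $t$ for which at least one of two given functions is not constant.

By \eqref{idem} and \eqref{rec},
\[
E(F\circ\mu_0)=\lim_{a\to\up}\lim_{b\to\up}E(F_{a+b})=\lim_{c\to\up}E(F_c)=E(F).
\]
For $k>0$ we have $(F\circ\mu_k)_a=F_a\circ\mu_{k-1}$, so the last assertion follows by induction on $k$.
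\end{proof}

\subsection{The markings of an archimedean set}

Let $A\subset\R$ be the inverse image of a set of $q\geq1$ points of $S^1$. With its order and the automorphism $s\mapsto s+1$, it is an archimedean set \cite{CC}. Choose a base point $b\in A$, and list the elements of $A\cap[b,\infty)$ as $b=b_0<b_1<\cdots$, so that $b_{i+q}=b_i+1$.

\begin{defn} A \emph{marking} of $(A,b)$ is a pair of strictly increasing maps $\theta:\N\to\N$ and $u:A\cap[b,\infty)\to\N$ such that
\[
u(b)=0,\qquad u(s+1)=\theta(u(s))\quad\text{for all } s.
\]
\end{defn}

The coordinates of a marking are the sequence
\[
(a_0,\dots,a_{q-1},N_0,N_1,\dots),\qquad a_i=u(b_{i+1})-u(b_i),\quad N_j=\theta(j+1)-\theta(j).
\]
They identify the set of markings with $\mathcal S$. Indeed, the $a_i$ determine $u(b_0)<\dots<u(b_q)=\theta(0)$, the $N_j$ then determine $\theta$, and the relation $u(s+1)=\theta(u(s))$ extends $u$ to a strictly increasing map. Each value of $\theta$ or $u$ is a locally constant function of the coordinates. We may therefore apply $E$ to bounded locally constant functions of a marking.

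Let $(A',b')$ be a second pair with $A'\subset A$ and $b'\geq b$. A marking $(\theta,u)$ of $(A,b)$ restricts to a marking $R(\theta,u)=(\theta',u')$ of $(A',b')$, where
\begin{equation}\label{restr}
\theta'(j)=\theta(j+c)-c,\qquad u'(s)=u(s)-c,\qquad c=u(b').
\end{equation}
The maps $R$ are continuous and compatible with composition.

\begin{lem}\label{lemR} For every $F\in\mathcal F$ one has $E(F\circ R)=E(F)$.
\end{lem}

\begin{proof}
One passes from $(A,b)$ to $(A',b')$ by advancing the base point one step at a time, and then deleting one $\Z$-orbit at a time. It suffices to treat these two operations.

Deleting the orbit of $b_i$, with $0<i<q$, replaces the coordinates $a_{i-1},a_i$ by their sum. Thus $R=\mu_{i-1}$, and Lemma \ref{lemE} applies.

Suppose next that $A'=A$ and $b'=b_1$, so that $c=a_0$. We have
\[
u(b_{q+1})-u(b_q)=\theta(a_0)-\theta(0)=N_0+\dots+N_{a_0-1}.
\]
Hence $R$ is given in coordinates by
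\[
(a_0,\dots,a_{q-1},N_0,N_1,\dots)\mapsto(a_1,\dots,a_{q-1},\,N_0+\dots+N_{a_0-1},\,N_{a_0},N_{a_0+1},\dots).
\]
In other words $(F\circ R)_a=F\circ(\mu_{q-1})^{a-1}$. By Lemma \ref{lemE}, $E((F\circ R)_a)=E(F)$ for every $a$. Now apply \eqref{rec}.
\end{proof}

\subsection{The words associated to a marking}

Let $(\theta,u)$ be a marking of $(A,b)$. Since $\theta(0)>0$, the integers $L_j=\theta(j)-j$ are positive. We define positive words in $\Phi$ by
\[
\gamma_0=1,\qquad \gamma_j=r_{L_0}r_{L_1}\cdots r_{L_{j-1}}.
\]
The restricted marking \eqref{restr} has $L'_j=L_{j+c}$. Its words therefore satisfy
\begin{equation}\label{words}
\gamma'_{u'(s)}=\gamma_c^{-1}\gamma_{u(s)}.
\end{equation}

\begin{lem}\label{lemreg} Let $s\in A$ with $s\geq b$, and let $\bar s\in[b,b+1)$ be congruent to $s$ modulo $\Z$. Then $\gamma_{u(s)}\cdot0$ is defined and equals $u(\bar s)$.
\end{lem}

\begin{proof}
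Put $v=u(\bar s)<\theta(0)$ and $O=\{\theta^k(v)\mid k\geq0\}$, so that $u(s)\in O$. For $j\in\N$, write $j+i_j$ for the least element of $O$ which is $\geq j$. This element is either $v$ or the image under $\theta$ of an integer less than $j$. In both cases it is less than $\theta(j)$, so $i_j<L_j$.

If $i_j>0$, then $i_{j+1}=i_j-1$. If $i_j=0$, the element of $O$ following $j$ is $\theta(j)$, and $i_{j+1}=L_j-1$. In both cases $r_{L_j}\cdot i_{j+1}=i_j$. By induction $\gamma_j\cdot i_j=i_0=v$ for all $j$. For $j=u(s)$ we have $i_j=0$.
\end{proof}

\subsection{Proof of Proposition \ref{propJ}}

Let $f\in C_b^d(\Phi)$. Let $s=(s_0<\dots<s_d)$ be real numbers which are distinct modulo $\Z$. Using the markings of the pair $(\{s_0,\dots,s_d\}+\Z,\ s_0)$, set
\[
If(s)=E\Big((\theta,u)\mapsto f(\gamma_{u(s_0)},\dots,\gamma_{u(s_d)})\Big).
\]
This expression is linear in $f$ and has three further properties.

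(a) The number $If(s)$ lies between the bounds of $f$ on the regular tuples whose type is the cyclic order of $s$ modulo $\Z$. Indeed, by Lemma \ref{lemreg}, only these tuples occur.

(b) The number $If(s)$ is unchanged when one applies to $s$ an increasing homeomorphism of $\R$ which commutes with integer translations. Such a map identifies the two sets of markings and preserves the coordinates.

(c) For $d\geq1$, $h\in C_b^{d-1}(\Phi)$ and $0\leq i\leq d$, one has $I(\partial_i^*h)(s)=Ih(\partial_is)$. To see this, let $F$ be the function which defines $Ih(\partial_is)$, and let $R$ be the restriction from the pair attached to $s$ to the pair attached to $\partial_is$. By \eqref{words} and the left invariance of $h$, the function which defines $I(\partial_i^*h)(s)$ is $F\circ R$. Lemma \ref{lemR} gives the equality.

It remains to average over the lifts of a cyclic order. Let $\mm$ be a Banach limit at $+\infty$ on $\ell^\infty(\Z)$. Extend $If$ by zero to the tuples which are not increasing. Given a cyclic order $\sigma$, choose real numbers $x_0,\dots,x_d$ which realize it modulo $\Z$, and put
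\[
Jf(\sigma)=\mm_{k_0}\mm_{k_1}\cdots\mm_{k_d}\ If(x_0+k_0,\dots,x_d+k_d),
\]
where the mean over $k_d$ is taken first. Two choices of the $x_i$ differ by a homeomorphism as in (b), followed by integer translations of the individual entries. Since $\mm$ is translation invariant, $Jf(\sigma)$ is well defined.

The iterated mean depends only on the values at increasing tuples, because an increasing initial segment remains increasing when a sufficiently large entry is appended. Thus (a) gives the required bounds. For the same reason, (c) shows that $J(\partial_i^*h)(\sigma)$ is the iterated mean of $Ih(\partial_i(x+k))$. This function does not involve $k_i$, so its iterated mean is $Jh(\partial_i\sigma)$. Hence $J\delta=\delta J$. \qed

We shall use the proposition in the following form.

\begin{cor}\label{corJ} Let $f\in C_b^{2n}(\Phi)$, $h\in C_b^{2n-1}(\Phi)$ and $\varphi\in\Cyc^{2n}$. Suppose that $f(w)=\varphi(\tp(w))+\delta h(w)$ for every regular tuple $w$. Then $\|f\|\geq|\Lambda(\varphi)|$.
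\end{cor}

\begin{proof}
Proposition \ref{propJ} gives $J(f-\delta h)=\varphi$ and $\|Jf\|\leq\|f\|$. By \eqref{Lambda}, $\Lambda(\varphi)=\Lambda(Jf)-\Lambda(\delta Jh)=\Lambda(Jf)$, which has absolute value at most $\|f\|$.
\end{proof}

\section{The norm of $e^n$ and flat circle bundles}\label{sectflat}

We first compute the norm of the bounded class for dense actions. We then pass to ordinary cohomology, and to manifolds, through Thompson's group.

\subsection{The norm associated to a dense action}

For an action $\rho:G\to\Homeo$, the class $\rho^*e_b$ is represented by the pull-back of $-\Or/2$ under the orbit map $o(g)=\rho(g)(0)$; see \cite{Fr}. The sign has no effect on norms and we disregard it.

\begin{thm}\label{dense} For every $\rho:G\to\Homeo$ one has $\|\rho^*e_b^n\|\leq c_n$. Equality holds when $\rho(G)$ is dense.
\end{thm}

\begin{proof}
Alternation of cochains induces the identity on bounded cohomology. The alternation of $(\Or/2)^n$ vanishes on tuples with a repeated point. On distinct points in cyclic order $\sigma$, it equals $\sgn(\sigma)\Lambda((\Or/2)^n)=\pm c_n$. This proves the upper bound.

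Suppose that $\rho(G)$ is dense. Consider the points $\xi_i=1-2^{-i}\in S^1$ for $i\in\N$. For each $L\geq1$, choose $t_L\in\Homeo$ with $t_L(\xi_i)=\xi_{r_L\cdot i}$ for $i<L$. Since $\Phi$ is free, there are homomorphisms $\phi_m:\Phi\to G$ such that $\rho\phi_m(r_L)\to t_L$ as $m\to\infty$, for every $L$. Then
\[
C_b^\bullet(G)\to C_b^\bullet(\Phi),\qquad f\mapsto\hat f=\lim_{m\to\up}\phi_m^*f
\]
(pointwise limit) is a cochain map of norm at most one. If $w$ is regular, the points $o(\phi_m(w_k))$ converge to the distinct points $\xi_{w_k\cdot0}$. For large $m$ their cyclic order is therefore $\tp(w)$.

Any representative of the class has the form $f=o^*(\Or/2)^n+\delta h$ with $h$ bounded. For regular $w$ we get
\[
\hat f(w)=(\Or/2)^n(\tp(w))+\delta\hat h(w).
\]
Corollary \ref{corJ} and \eqref{Lambda} give $\|f\|\geq\|\hat f\|\geq c_n$.
\end{proof}

The theorem covers the groups of orientation-preserving $C^r$ diffeomorphisms for $0\leq r\leq\infty$ or $r=\omega$, the piecewise linear group, and $T$. Some hypothesis on $\rho$ is needed, since $e_b^2$ vanishes on ${\rm PSL}_2(\R)$ \cite{BM}.

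\subsection{The $\ell^1$-seminorm on the homology of $T$}

Recall that $T$ is the group of piecewise linear homeomorphisms of $S^1$ which preserve the dyadic points and have dyadic breakpoints and slopes in $2^\Z$. It is finitely presented and dense in $\Homeo$. We use two known results.

(T1) The group $T$ is conjugate in $\Homeo$ to a group of smooth diffeomorphisms, and $e^n\neq0$ in $H^{2n}(T;\R)$ for all $n$ (Ghys and Sergiescu \cite{GS}).

(T2) One has $H_b^\bullet(T;\R)=\R[e_b]$ (\cite{MN}; this also follows from \cite{Mo} and \cite{FLM}).

\begin{prop}\label{propT} Every $z\in H_{2n}(T;\R)$ satisfies $\|z\|_1=|\langle e^n,z\rangle|/c_n$, and the $\ell^1$-seminorm vanishes in odd degrees. If $M$ is a closed oriented connected $2n$-manifold with $\pi_1(M)=T$, then
\[
\|M\|=\frac{(2n)!}{n!}\,|\langle e^n,[M]\rangle|.
\]
\end{prop}

\begin{proof}
By Gromov's duality \cite{Gr,Fr}, $\|z\|_1$ is the supremum of $\langle\beta,z\rangle$ over the bounded classes $\beta$ with $\|\beta\|\leq1$. By (T2) and Theorem \ref{dense}, these classes are the $\lambda e_b^n$ with $|\lambda|\leq1/c_n$ in degree $2n$, and they are zero in odd degrees. By Gromov's mapping theorem \cite{Gr,Fr}, the classifying map $M\to BT$ preserves the $\ell^1$-seminorm. This gives the last formula.
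\end{proof}

\subsection{The Milnor--Wood inequality in dimension $2n$}

\begin{thm}\label{MW} Every oriented flat circle bundle over a closed oriented $2n$-manifold $M$ satisfies $|\langle e^n,[M]\rangle|\leq c_n\|M\|$. For every $n\geq1$ there is a smooth flat circle bundle over a smooth $M$ for which the two sides are equal and non-zero. In particular the ordinary class $e^n$ has norm $c_n$ on the discrete groups ${\rm Diff}^r_+(S^1)$, $0\leq r\leq\infty$.
\end{thm}

\begin{proof}
The inequality follows from the upper bound in Theorem \ref{dense}. For $n=1$, the unit tangent bundle of a closed hyperbolic surface gives equality.

Let $n\geq2$. By (T1), $e^n$ is non-zero on some class of $H_{2n}(T;\Z)$. By Thom's theorem \cite{Th}, a non-zero multiple of this class is represented by a map $M\to BT$, where $M$ is a smooth closed oriented manifold. After connected sums of its components, and with copies of $S^1\times S^{2n-1}$, we may assume that $M$ is connected and that $\pi_1(M)\to T$ is onto. Since $T$ is finitely presented, the kernel is normally generated by finitely many loops. Since $2n\geq4$, surgery on these loops makes $\pi_1(M)\to T$ an isomorphism. All these operations are bordisms over $BT$, so they preserve $\langle e^n,[M]\rangle\neq0$.

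The smooth action of $T$ in (T1) now defines a smooth flat circle bundle over $M$, and Proposition \ref{propT} gives equality. Evaluation on $[M]$ gives the lower bound in the last assertion.
\end{proof}

\section{The norm of $e^n$ and mapping class groups}\label{sectmcg}

We view a marked point on a surface as a boundary circle $\partial_0=\R/\Z$ which homeomorphisms and isotopies are not required to fix pointwise. A homeomorphism can be equipped with a lift to $\R$ of its restriction to $\partial_0$. The isotopy classes of such pairs form a central extension of the mapping class group by $\Z$, whose kernel is generated by the Dehn twist along $\partial_0$. The class of this extension is the Euler class $e$. For $\Mod_{g,1}$ with $g\geq2$, it agrees up to sign with the Euler class of Nielsen's action on the circle \cite{Mor,FM}.

\begin{thm}\label{mcg} The norm of $e^n\in H^{2n}(\Mod_{g,1};\R)$ is at most $c_n$ for $g\geq2$, and it tends to $c_n$ as $g\to\infty$.
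\end{thm}

The upper bound follows from Theorem \ref{dense}. For the lower bound we have to treat all bounded cocycles in the \emph{ordinary} class $e^n$, and there is no analogue of (T2). In \S\ref{sectrays} we pass to infinite genus and introduce a complex of rays. In \S\ref{sectborel} we push cocycles down to this complex. In \S\ref{secttransfer} we transfer cochains to $\Phi$, where Corollary \ref{corJ} applies.

\subsection{The complex of rays}\label{sectrays}

For $k\in\N$, let $\ell_k$ be the half-line of argument $1/(k+1)$ in the region $|x|\geq1$ of the plane. For each $j\geq1$ and each $k\leq j$, attach an orientable handle inside the annulus $j<|x|<j+1$, with one foot between $\ell_k$ and $\ell_{k+1}$ and the other in the left half-plane. Call the resulting surface $S$, and let $\Sigma_j$ be its part over $|x|\leq j$. Each $\Sigma_j$ has one boundary component. By construction, $\Sigma_{j+1}\setminus\Sigma_j$ remains connected after removal of any of the lines $\ell_0,\dots,\ell_j$.

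We mark the origin and put
\[
G=\varinjlim\Mod(\Sigma_j,0),\qquad \Gamma=\varinjlim\Mod(\Sigma_j),
\]
where $\partial\Sigma_j$ is fixed pointwise. Forgetting the marked point gives a homomorphism $G\to\Gamma$. We use two known results.

(M1) The stable mapping class group $\Gamma$ satisfies $H_b^d(\Gamma;\R)=0$ for all $d>0$ (Campagnolo, Fournier-Facio, Lodha and Moraschini \cite{CFLM}).

(M2) An inclusion of compact connected oriented surfaces with non-empty boundary induces an isomorphism on the $d$-th homology of their mapping class groups, once the genus of the smaller surface is large in terms of $d$ (Harer \cite{Ha}).

Replace the origin by the circle $\partial_0$. A \emph{ray with label $k$} is a properly embedded half-line which starts on $\partial_0$ and coincides with $\ell_k$ outside a compact set. A \emph{system} is a non-empty finite family of disjoint rays with distinct labels. Both are taken up to compactly supported isotopy. A system is determined by the isotopy classes of its rays (the Alexander method, \cite[\S2.3]{FM}). The initial points of its rays give it a cyclic order.

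\begin{lem}\label{lemrays} $(i)$ Every cyclic order on a non-empty finite set of labels is realized by a system, which is unique up to the action of $G$.

$(ii)$ The stabilizer $G_\alpha$ of a system $\alpha$ is isomorphic to $\Gamma$. The composite $G_\alpha\subset G\to\Gamma$ induces an isomorphism in homology.
\end{lem}

\begin{proof}
Let $C_j$ be the surface obtained by cutting the marked surface $\Sigma_j$ along $\alpha$. Take $j$ so large that the labels are less than $j$ and the rays are standard outside $\Sigma_{j-1}$. Each component of $C_j$ contains a side of a ray, so it meets the connected set $(\Sigma_j\setminus\Sigma_{j-1})\setminus\alpha$. Hence $C_j$ is connected.

$(i)$ By connectedness, one can add to a system a ray with any new label, starting in any prescribed gap of $\partial_0$. This gives existence. For two systems with the same labels and cyclic order, the connected surfaces $C_j$ have the same Euler characteristic and the same boundary pattern. By the classification of surfaces, they are homeomorphic compatibly with the gluing and with the identity of $\partial\Sigma_j$. This gives uniqueness.

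$(ii)$ Let $U$ be the complement of $\partial_0$ and of the rays. It is exhausted by slightly shrunken copies $C'_j$ of the $C_j$, and their genus tends to infinity. An element of $G_\alpha$ has a representative which is the identity near $\partial_0$ and near the rays, so $\varinjlim\Mod(C'_j)\to G_\alpha$ is onto. It is injective by \cite[Theorem 3.18]{FM}, since the complement of $C'_j$ in $\Sigma_j$ is connected and contains both $\partial\Sigma_j$ and the marked point.

Every boundary circle of $C_j$ contains an arc of $\partial\Sigma_j$, so $U\setminus C'_j$ is connected. Thus $U$ is an orientable surface with one end and infinite genus. By the classification of non-compact surfaces it is homeomorphic to $S$, and $G_\alpha\cong\Gamma$. The last assertion is (M2), applied to $C'_j\subset\Sigma_j$.
\end{proof}

\subsection{The Borel construction of the complex of rays}\label{sectborel}

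Let $D_d$ be the set of tuples $(\alpha_0,\dots,\alpha_d)$ of rays which belong to a common system, with repetitions allowed. Let $K_d=G^{d+1}\times D_d$. These sets form simplicial $G$-sets $D$ and $K$. A cochain on either of them will mean a $G$-invariant one. We regard the cochains of $G$ and of $D$ as cochains on $K$ through the two projections. The cyclic order of systems defines a cocycle $\Or$ on $D$.

\begin{lem}\label{lemborel} $(i)$ Every bounded cocycle on $K$ has the form $\varphi+\delta h$, where $\varphi$ is a bounded cocycle on $D$ and $h$ is a bounded cochain on $K$.

$(ii)$ A cocycle on $D$ which is a coboundary on $K$ is a coboundary on $D$. (No boundedness is required here.)

$(iii)$ On $K$, the class $e$ is represented up to sign by $\Or/2$.
\end{lem}

\begin{proof}
The Eilenberg--Zilber maps and homotopies are finite sums of simplicial operators, so they are bounded and equivariant. The ordinary and the bounded cohomology of $G\backslash K$ are therefore computed by the double complex of invariant functions, respectively bounded invariant functions, on $G^{b+1}\times D_a$.

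$(i)$ Fix $a$. The corresponding column of the bounded double complex is the $\ell^\infty$-product of the complexes $\ell^\infty(G^{\bullet+1})^{G_\alpha}$, where $\alpha$ runs over orbit representatives in $D_a$. These complexes are exact in positive degrees by (M1) and Lemma \ref{lemrays}. All the $G_\alpha$ are isomorphic, so the open mapping theorem bounds primitives uniformly in $\alpha$ (see \cite[\S\S2--3]{MN}). Each column is thus a resolution of $\ell^\infty(D_a)^G$, and $(i)$ follows.

$(ii)$ The map $G\backslash K\to(G\backslash D)\times B\Gamma$ induces, on the cohomology of the columns of the ordinary double complexes, the maps $\prod_\alpha H^b(\Gamma)\to\prod_\alpha H^b(G_\alpha)$. These are isomorphisms by Lemma \ref{lemrays}. Hence the map is an isomorphism in cohomology. The cohomology of $G\backslash D$ injects into that of the product, which proves $(ii)$.

$(iii)$ Let $\tilde G$ be the central extension of $G$ defining $e$, and let $z$ be the generator of its kernel given by translation by $1$. Let $\tilde D_0$ be the set of isotopy classes of rays equipped with a lift $s\in\R$ of the initial point. The group $\tilde G$ acts on $\tilde D_0$, and $\tilde D_0/\langle z\rangle=D_0$. The action of $\langle z\rangle$ is free, because $\partial_0$ has infinite order in the fundamental group.

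Consider lifts $\tilde\alpha_0,\tilde\alpha_1$ of a pair in $D_1$. If the rays are distinct, represent them disjointly and set $\eta(\tilde\alpha_0,\tilde\alpha_1)=\lfloor s_1-s_0\rfloor+\frac12$. This number does not change under isotopies of the system. If the rays are equal, set $\eta(\tilde\alpha_0,z^k\tilde\alpha_0)=k$. The function $\eta$ is antisymmetric and $\tilde G$-invariant, and
\begin{equation}\label{equiv}
\eta(z^ax,z^by)=\eta(x,y)+b-a.
\end{equation}
Thus $\delta\eta$ descends to $D$. Taking lifts in an interval of length less than one shows that $\delta\eta=\Or/2$.

Set-theoretic sections of $\tilde G\to G$ and $\tilde D_0\to D_0$ give $\tilde G$-invariant functions $\nu$ on $\tilde G\times\tilde G$ and $\tau$ on $\tilde G\times\tilde D_0$ which also satisfy \eqref{equiv}. The cocycle $\delta\nu$ descends to $G$ and represents $\pm e$. By \eqref{equiv}, the expression
\[
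\nu(\tilde g_0,\tilde g_1)-\eta(\tilde\alpha_0,\tilde\alpha_1)+\tau(\tilde g_1,\tilde\alpha_1)-\tau(\tilde g_0,\tilde\alpha_0)
\]
does not depend on the four lifts. It defines a $1$-cochain on $K$ whose coboundary is $\delta\nu-\Or/2$.
\end{proof}

\subsection{The cochain of $\Phi$ associated to a cochain on $K$}\label{secttransfer}

Fix $m\geq1$, and let $\mathfrak S_m$ be the group of permutations of $\{0,\dots,m-1\}$. For each $\pi\in\mathfrak S_m$, choose a system $(\alpha^\pi_0,\dots,\alpha^\pi_{m-1})$, listed in its cyclic order, in which $\alpha_i^\pi$ has label $\pi(i)$. For $y=(g,\pi)$ in $Y=G\times\mathfrak S_m$, put
\[
\alpha_i(y)=g\alpha_i^\pi,\qquad \kappa(y)=(g,\alpha_0(y))\in K_0.
\]
For $L\leq m$, let $\zeta_L\in\mathfrak S_m$ be the cycle $(0\,1\cdots L-1)$. By Lemma \ref{lemrays}$(i)$, there is $g_{\pi,L}\in G$ with $g_{\pi,L}\,\alpha_i^{\pi\zeta_L}=\alpha^\pi_{\zeta_L(i)}$ for all $i<L$. We define a right action of $\Phi$ on $Y$ by
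\[
(g,\pi)\,r_L=(g\,g_{\pi,L},\ \pi\zeta_L)\qquad(L\leq m),
\]
with $r_L$ acting trivially for $L>m$. This action commutes with the left action of $G$, and $\alpha_i(yr_L)=\alpha_{r_L\cdot i}(y)$ for $i<L\leq m$. By induction on the length of words, every regular tuple $w$ in the letters $r_1,\dots,r_m$ satisfies
\begin{equation}\label{follow}
\alpha_0(yw_k)=\alpha_{w_k\cdot0}(y).
\end{equation}
In particular $(\kappa(yw_0),\dots,\kappa(yw_d))$ is a simplex of $K$, and its rays have cyclic order $\tp(w)$.

Let $h$ be a $d$-cochain on $K$, extended by zero to $K_0^{d+1}$. Define
\[
h_m(w_0,\dots,w_d)=\frac1{m!}\sum_{y\in G\backslash Y}h\big(\kappa(yw_0),\dots,\kappa(yw_d)\big).
\]
This is a cochain of $\Phi$, because $\Phi$ permutes the $m!$ elements of $G\backslash Y$. Clearly $\|h_m\|\leq\|h\|$.

By Lemma \ref{lemrays}$(i)$, the value of a $d$-cochain $\varphi$ on $D$ at a tuple of distinct rays depends only on their labels and their cyclic order. For $d<m$, let $\bar\varphi_m\in\Cyc^d$ be the average of $\varphi$ over all choices of distinct labels in $\{0,\dots,m-1\}$.

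\begin{lem}\label{lemtransfer} In degrees less than $m$, the map $\varphi\mapsto\bar\varphi_m$ commutes with $\delta$. For regular tuples $w$ in the letters $r_1,\dots,r_m$, one has
\[
(\delta h)_m(w)=\delta(h_m)(w),\qquad \varphi_m(w)=\bar\varphi_m(\tp(w)).
\]
\end{lem}

\begin{proof}
Omitting one entry of a uniformly distributed injective labelling gives a uniformly distributed injective labelling. This proves the first assertion. The first formula holds because all the tuples involved are simplices of $K$. For the second, \eqref{follow} shows that the rays attached to $y=(1,\pi)$ have labels $\pi(w_k\cdot0)$. As $\pi$ runs over $\mathfrak S_m$, these form a uniformly distributed injective labelling.
\end{proof}

\subsection{Proof of Theorem \ref{mcg}}

Let $f$ be a bounded cocycle of $G$ in the ordinary class $e^n$. We claim that $\|f\|\geq c_n$.

By Lemma \ref{lemborel}$(i)$, on $K$ we can write $f=\varphi+\delta h$, with $h$ bounded and $\varphi$ a bounded cocycle on $D$. By parts $(iii)$ and $(ii)$ of that lemma, $\varphi=\pm(\Or/2)^n+\delta\chi$ for some cochain $\chi$ on $D$, which may be unbounded. Lemma \ref{lemtransfer} and \eqref{Lambda} give $\Lambda(\bar\varphi_m)=\pm c_n$ for all $m>2n$, with a sign independent of $m$.

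Let $\hat f$, $\hat h$ and $\bar\varphi$ be the pointwise limits along $\up$ of the uniformly bounded sequences $f_m$, $h_m$ and $\bar\varphi_m$. Since $\Cyc^{2n}$ is finite dimensional, $|\Lambda(\bar\varphi)|=c_n$. By Lemma \ref{lemtransfer}, every regular tuple $w$ satisfies
\[
\hat f(w)=\bar\varphi(\tp(w))+\delta\hat h(w).
\]
Corollary \ref{corJ} gives $\|f\|\geq\|\hat f\|\geq c_n$, as claimed.

Let $0<\varepsilon<c_n$. There is a real cycle $Z$ of $G$ with $\ell^1$-norm at most $1$ and $|\langle e^n,Z\rangle|>c_n-\varepsilon$. Otherwise the Hahn--Banach theorem would extend the functional $e^n$ from the cycles to a cochain of norm at most $c_n-\varepsilon$. That cochain would be a cocycle in the class $e^n$, contrary to the claim.

The cycle $Z$ is finite, so it comes from $\Mod(\Sigma_j,0)$ for some $j$. For every sufficiently large $g$, the surface $\Sigma_j$ embeds in the closed surface of genus $g$. The induced homomorphism $\Mod(\Sigma_j,0)\to\Mod_{g,1}$ pulls $e$ back to $e$. Evaluation on the image of $Z$ shows that $\|e^n\|>c_n-\varepsilon$ on $\Mod_{g,1}$. \qed

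\appendix
\section{The alternation of the powers of the orientation cocycle}\label{app}

We prove the identities \eqref{Lambda}. The coefficient is the one found in \cite{Ig,MS}, and the proof is included for completeness.

\begin{lem}\label{lemapp} The functional $\Lambda$ has norm at most one and vanishes on coboundaries. Moreover $\Lambda(\Or^n)=2^nn!/(2n)!$.
\end{lem}

\begin{proof}
The number $\Lambda(\varphi)$ is the expectation of $\sgn\cdot\varphi$ for a uniformly distributed cyclic order of $x_0,\dots,x_{2n}$. This gives the bound on the norm.

Fix the cyclic order of the points other than $x_i$. The point $x_i$ is equally likely to lie in each of the $2n$ gaps, and the sign changes when it moves from one gap to the next. Thus $\Lambda(\partial_i^*\chi)=0$ for every $i$ and every $\chi\in\Cyc^{2n-1}$, and so $\Lambda\circ\delta=0$.

Now fix the cyclic order of $x_0,\dots,x_{2n-2}$, and cut the circle just before $x_{2n-2}$. The $2n$ points other than $x_{2n-2}$ occupy the positions $1,\dots,2n$. The positions $(i,j)$ of $(x_{2n-1},x_{2n})$ are uniformly distributed among the pairs with $i\neq j$, and $\Or(x_{2n-2},x_{2n-1},x_{2n})$ is the sign of $j-i$. The number of inversions between these two points and the earlier ones is $(2n-i)+(2n-j)-1$. Hence
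\[
\sgn(x_0,\dots,x_{2n})\,\Or(x_{2n-2},x_{2n-1},x_{2n})=(-1)^{i+j+1}\,\sgn(x_0,\dots,x_{2n-2}).
\]
The sum of $(-1)^{i+j+1}$ over the $2n(2n-1)$ pairs is $2n$. Therefore $\Lambda(\Or^n)=\Lambda(\Or^{n-1})/(2n-1)$, and by induction
\[
\Lambda(\Or^n)=\frac1{1\cdot3\cdots(2n-1)}=\frac{2^nn!}{(2n)!}.\qedhere
\]
\end{proof}

\end{document}
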